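\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{proposition*}{Proposition}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\dl}{\,d\lambda}
\newcommand{\mean}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{(Co)-Higgs Bundles and Hyperbolic Points\\ of Non-K\"ahler Manifolds}
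\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we relate the existence of stable Higgs and co-Higgs fields to Kobayashi hyperbolicity. Our main result concerns compact complex manifolds that have a Hermitian form $\omega$ with $i\ddb\omega\leq 0$, a class containing all surfaces and all K\"ahler, pluriclosed and Vaisman manifolds. We prove that if such a manifold is hyperbolic at a single point, then it is Moishezon and of general type. We also give a necessary and sufficient condition for the existence of non-trivial stable (co)-Higgs sheaves on any compact Gauduchon manifold. It follows that, in the above class, a manifold with a non-trivial stable co-Higgs sheaf is nowhere hyperbolic. We then list all compact complex surfaces that carry non-trivial stable co-Higgs bundles, with no restriction on the rank.
\end{abstract}

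\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n\geq 2$. Fix a Gauduchon metric $g$ and a holomorphic vector bundle $V$ on $X$. A \emph{$V$-pair} $(E,\phi)$ is a reflexive sheaf $E$ together with a \emph{Higgs field} $\phi:E\to E\otimes V$ satisfying $\phi\wedge\phi=0$. The pair is \emph{$g$-stable} if the slope $\mu=\deg_g/\rank$ satisfies
\[ \mu(\mc S)<\mu(E) \]
for all subsheaves $\mc S$ with $0<\rank\mc S<\rank E$ and $\phi(\mc S)\subset\mc S\otimes V$. It is \emph{non-trivial} if $\phi$ is trace-free and non-zero. On a surface, reflexive sheaves are vector bundles.

When $V$ is $\mc T_X^*$, $\mc T_X$ or $K_X$, one speaks of \emph{Higgs sheaves} \cite{Hit87,Simpson}, \emph{co-Higgs sheaves} \cite{Hit11,Rayan1} or \emph{Vafa--Witten pairs}. On curves, non-trivial stable Higgs bundles require genus at least two \cite{Hit87}, and non-trivial stable co-Higgs bundles require genus zero \cite{Rayan1}. Boulter and Moraru \cite{BM} found the same restrictions on the base of a non-K\"ahler principal elliptic surface. Restrictions on rank-2 co-Higgs bundles over K\"ahler surfaces are due to Rayan \cite{Rayan2} and Corr\^ea \cite{Correa}; see also \cite{BH}. These results suggest that Higgs fields belong to hyperbolic manifolds and co-Higgs fields to non-hyperbolic ones. Our aim is to prove a precise form of this in every dimension and rank, without a K\"ahler assumption. We begin, in section \ref{criterion}, with the following criterion:

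\begin{proposition*}
Non-trivial $g$-stable $V$-pairs exist on $X$ if and only if $V$ has a subsheaf of positive degree, or $h^0(Y,p^*V)>h^0(X,V)$ for some connected finite \'etale cover $p:Y\to X$.
\end{proposition*}

If $X$ is projective, a subsheaf of $\mc T_X$ of positive degree forces $X$ to be covered by rational curves \cite{BDPP,CP}. This fails for non-K\"ahler manifolds: Hopf surfaces have such subsheaves and contain no rational curve. We show that what survives is the degeneracy of the Kobayashi metric at every point.

Following Royden \cite{Royden}, we call $X$ \emph{hyperbolic at $x$} if $x$ has a neighbourhood $U$ such that $|f'(0)|$ is bounded over all holomorphic maps $f$ from the unit disc to $X$ with $f(0)\in U$. A Hermitian metric $\omega$ is \emph{plurinegative} if $i\ddb\omega$ is non-positive on every complex tangent 2-plane. This condition comes from Ivashkovich's work on meromorphic extension \cite{Iva}. It holds for K\"ahler and pluriclosed metrics, for Gauduchon metrics on surfaces, and for Vaisman metrics. Sections \ref{discs} and \ref{hyperbolic} are devoted to our main result:

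\begin{theorem*}
Let $X$ be a compact complex manifold admitting a plurinegative metric. If $X$ is hyperbolic at one point, then $K_X$ is big. In particular, $X$ is Moishezon and of general type.
\end{theorem*}

Combining it with the criterion, we obtain:

\begin{corollary*}
Let $X$ be a compact complex manifold admitting a plurinegative metric.
\begin{enumerate}
\item If $X$ carries a non-trivial stable co-Higgs sheaf for some Gauduchon metric, then $X$ is hyperbolic at no point.
\item If $X$ is hyperbolic at some point, then it carries non-trivial stable Higgs sheaves and Vafa--Witten pairs for every Gauduchon metric.
\end{enumerate}
\end{corollary*}

The theorem belongs with conjectures of Kobayashi and Lang. Kobayashi predicted that a compact hyperbolic manifold has ample canonical bundle. This was proved by OpenAI \cite{OAI} in the K\"ahler case and by Qin and Tian \cite{QT} in general; see also \cite{LSWZ,Zhang}. Lang \cite{Lang} predicted that a projective variety is of general type exactly when it is hyperbolic modulo a proper subvariety, and Qin and Tian also proved that the second property implies the first. In our theorem, the hypothesis is imposed at one point, nothing is assumed about the set where the Kobayashi metric degenerates, and $X$ need not be projective or K\"ahler. On the other hand, we have not been able to remove the plurinegativity assumption, which \cite{QT} does not need for manifolds that are hyperbolic everywhere.

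Our proof builds on the method of extremal discs of \cite{OAI}; deformations of discs were also used by Du, Guo and Xie \cite{DGX} to construct rational curves. From \cite{OAI} we take the idea of maximising a functional penalised by area, the use of dilations to obtain boundary regularity, and the variation along a frame that is unitary on the boundary. The main difficulty in our setting is that discs do not form a normal family. A maximising sequence may bubble, and its limit is then not a maximum. We overcome this by adding pluriharmonic barriers to the functional. Each barrier raises the area of the limit by a fixed amount, so only finitely many can be needed. We also estimate the second variation for arbitrary Hermitian metrics. This lets us conclude by duality, without knowing that $K_X$ is nef.

Finally, in section \ref{surfaces}, we settle the existence problem for co-Higgs bundles in dimension two:

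\begin{theorem*}
A compact complex surface $X$ carries a non-trivial stable co-Higgs bundle for some Gauduchon metric if and only if one of the following holds:
\begin{enumerate}
\item $\kappa(X)=-\infty$, and the minimal model of $X$ is not an Inoue surface of type $S^+$ or $S^-$.
\item $X$ is a hyperelliptic surface, an Inoue surface of type $S^-$, or a properly elliptic surface with $c_2(X)=0$ and $H^0(X,\mc T_X)=0$.
\end{enumerate}
\end{theorem*}

\section{A criterion for trace-free Higgs fields}\label{criterion}

In this section, $(X,g)$ is any compact connected Gauduchon manifold of dimension $n\geq 2$.

\subsection{Degrees and slopes}

The form $\omega_g$ of $g$ satisfies $\ddb\omega_g^{n-1}=0$. The degree of a torsion-free sheaf is the integral against $\omega_g^{n-1}$ of a first Chern form of its determinant. Non-zero effective divisors have positive degree. A line bundle is pseudo-effective if and only if its degree is non-negative for all Gauduchon metrics \cite{Lamari}. Harder--Narasimhan filtrations exist \cite{Bruasse}, and we write $\mu_{\max}$ and $\mu_{\min}$ for their extreme slopes. Tensor products are taken modulo torsion.

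\begin{lemma}\label{tensor}
For torsion-free sheaves $\mc E$ and $\mc F$, we have
\[ \mu_{\max}(\mc E\otimes\mc F)\leq\mu_{\max}(\mc E)+\mu_{\max}(\mc F),\qquad
\mu_{\min}(\mc E\otimes\mc F)\geq\mu_{\min}(\mc E)+\mu_{\min}(\mc F). \]
\end{lemma}

\begin{proof}
By duality, it is enough to prove the first inequality. For vector bundles, it follows from \cite[Theorem 1.5]{LZZ}: up to a positive factor depending only on $g$, the number $\mu_{\max}$ is the infimum of the $t$ for which the bundle has a metric of mean curvature at most $t\,\mathrm{Id}$.

In general, choose a modification $\pi:X'\to X$ on which $\mc E$ and $\mc F$ pull back, modulo torsion, to bundles $\mc E'$ and $\mc F'$. Let $\omega'$ be a Gauduchon form on $X'$. For $t>0$, the form $\pi^*\omega_g^{n-1}+t\omega'^{\,n-1}$ is the $(n-1)$-th power of a Gauduchon form, and defines a slope $\mu_t$. Exceptional divisors have degree zero for $t=0$, so the $\mu_0$-slope of a sheaf on $X'$ is the $g$-slope of its direct image. Moreover, the $\omega'$-slopes of subsheaves of $\mc E'$ and $\mc F'$ are bounded above. Every non-zero subsheaf $\mc S'\subset\mc E'\otimes\mc F'$ therefore satisfies $\mu_t(\mc S')\leq\mu_{\max}(\mc E)+\mu_{\max}(\mc F)+Ct$. Now let $t\to0$.
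\end{proof}

\subsection{Existence of stable pairs}

Let $p:Y\to X$ be a finite \'etale cover, $F$ a reflexive sheaf on $Y$, and $\sigma\in H^0(Y,p^*V)$. Multiplication by $\sigma$ makes $p_*F$ into a $V$-pair, which we denote by $p_*(F,\sigma)$.

\begin{proposition}\label{pairs}
\begin{enumerate}
\item[(a)] If $\mu_{\max}(V)>0$, there is a non-trivial stable $V$-pair with $\phi\circ\phi=0$.
\item[(b)] If $\mu_{\max}(V)\leq0$, every stable $V$-pair is of the form $p_*(F,\sigma)$ with $Y$ connected. In this case, non-trivial stable $V$-pairs exist if and only if $h^0(Y,p^*V)>h^0(X,V)$ for some connected finite \'etale cover.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $\mc F\subset V$ be a semistable reflexive subsheaf of positive slope. Set $E=\mc O_X\oplus\mc F^*$. Let $\phi$ vanish on $\mc F^*$ and send $1\in\mc O_X$ to the inclusion, viewed as a section of $\mc F^*\otimes V$. An invariant subsheaf that projects non-trivially to $\mc O_X$ contains $\mc F^*$ generically, and so has full rank. Any other invariant subsheaf lies in $\mc F^*$ and has slope at most $\mu(\mc F^*)$. Since $\mu(\mc F^*)<0$, we have $\mu(\mc F^*)<\mu(E)$, and the pair is stable.

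(b) Let $(E,\phi)$ be stable and let $E_1$ be the maximal destabilising subsheaf of $E$. The map $E_1\to(E/E_1)\otimes V$ vanishes by Lemma \ref{tensor}. Hence $E_1$ is invariant, so $E_1=E$. Thus $E$ is semistable, and $\End E$ is semistable of degree zero.

Let $\mc A\subset\End E$ be the commutative $\mc O_X$-algebra generated by the image of $\phi:V^*\to\End E$. It is a quotient of a finite sum of tensor powers of $V^*$, so $\mu_{\min}(\mc A)\geq0$. Therefore, $\mc A$ is semistable of degree zero. Let $\mc N$ be the kernel of the map $\mc A\to\mc A^*$ given by the form $\tr_E(ab)$. It is an ideal, and it consists of nilpotent endomorphisms at a general point. If $\mc N\neq0$, then it is semistable of degree zero. The invariant subsheaf $\mc NE$ then satisfies $0<\rank\mc NE<\rank E$ and
\[ \mu(\mc NE)\geq\mu_{\min}(\mc N\otimes E)\geq\mu(E), \]
which contradicts stability. Hence $\mc N=0$.

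The determinant of $\mc A\to\mc A^*$ is now a non-zero section of a line bundle of degree zero, so it vanishes nowhere. Let $X^\circ$ be the set where $E$ and $\mc A$ are locally free. Over $X^\circ$, the form $\tr_E(ab)$ is non-degenerate on each fibre of $\mc A$, so these fibres are reduced algebras. Thus $\mc A$ defines a finite \'etale cover of $X^\circ$. As $X\setminus X^\circ$ has codimension at least two, it extends to an \'etale cover $p:Y\to X$, and the maps $V^*\to p_*\mc O_Y\to\End E$ extend as well. This says that $(E,\phi)=p_*(F,\sigma)$. The cover is connected, because a stable pair is not a direct sum.

If $\sigma$ is a pull-back, then $\phi$ is scalar, and vanishes if it is trace-free. Conversely, suppose that $\sigma\in H^0(Y,p^*V)$ is not a pull-back. We may assume that $p$ is Galois and, subtracting the average, that the conjugates of $\sigma$ sum to zero. Replace $Y$ by its quotient by the stabiliser of $\sigma$. Then $\sigma$ takes distinct values on a general fibre of $p$. An invariant subsheaf of $p_*(\mc O_Y,\sigma)$ therefore corresponds generically to a union of components of $Y$, so it has rank zero or full rank. This pair is stable and non-trivial.
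\end{proof}

\begin{remark}
The pair in (a) is Simpson's uniformising construction \cite{Simpson}. Part (b) parallels the theorem of Hwang, Kebekus and Peternell \cite{HKP} that deformations of maps onto non-uniruled varieties come from \'etale covers.
\end{remark}

\begin{corollary}\label{generaltype}
If $K_X$ is big, then for every Gauduchon metric, $X$ has non-trivial stable Higgs sheaves and Vafa--Witten pairs, and no non-trivial stable co-Higgs sheaf.
\end{corollary}

\begin{proof}
We have $\deg_gK_X>0$, so (a) applies to $\mc T_X^*$ and $K_X$. Campana and P\u aun \cite{CP} proved that on a projective manifold with pseudo-effective canonical bundle, every torsion-free quotient of the cotangent bundle has pseudo-effective determinant. Applying this to a projective modification of $X$ gives $\mu_{\max}(\mc T_X)\leq0$. Finite \'etale covers of $X$ are of general type, and so have no non-zero vector fields. We conclude by (b).
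\end{proof}

\section{Discs in plurinegative manifolds}\label{discs}

We now fix a plurinegative metric $\omega$ on $X$, and use it to measure lengths. In this section and the next, $f$ and $g$ denote \emph{discs}, that is, holomorphic maps $\D\to X$.

\begin{example}
Let $\Theta$ be a line bundle with a metric of negative curvature on a projective manifold, and let $X$ be the quotient of the complement of the zero section by a dilation. If $\psi$ is the squared norm, then $\omega=\psi^{-1}i\ddb\psi$ descends to a Hermitian metric on $X$, and $i\ddb\omega=-(i\ddb\log\psi)^2\leq0$. Over a curve, these are the surfaces studied in \cite{BM}. The same computation applies locally to every Vaisman metric.
\end{example}

We write $\D_r=\{|\zeta|<r\}$, $d\lambda$ for Lebesgue measure, and $\mean{u}{r}$ for the mean of $u$ on $|\zeta|=r$. For a form $\beta=i\sum\beta_{jk}dz_j\wedge d\bar z_k$, we set $\beta(v,w)=\sum\beta_{jk}v_j\bar w_k$. We use Jensen's formula in the form
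\begin{equation}\label{jensen}
\mean{u}{\rho}-\mean{u}{r}=\frac2\pi\int k_{r,\rho}\,u_{\zeta\bar\zeta}\dl,
\qquad k_{r,\rho}=\min\Big(\log\frac\rho r,\ \log^+\frac\rho{|\zeta|}\Big),
\end{equation}
for $0\leq r<\rho<1$. Let $\gamma$ be a second Hermitian metric, which is arbitrary, and let $\theta=\theta_\gamma=i\ddb\log\det\gamma$ be the curvature it induces on $K_X$. We set
\[ A(f;S)=\int_S|f'|^2\dl,\qquad A(f)=A(f;\D),\qquad
T(f)=\frac2\pi\int_\D\log\frac1{|\zeta|}\,\theta(f',f')\dl. \]
The last integral converges whenever the area $A(f)$ is finite.

\subsection{Compactness}

We recall two standard facts, valid in any compact Hermitian manifold \cite{Hummel,IS}. First, a holomorphic map of finite area from a punctured disc extends across the puncture. Second, there are constants $a_0,C_0>0$ such that, for any Euclidean disc $S\subset\D$ of centre $\zeta$ and radius $\rho$,
\begin{equation}\label{small}
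A(f;S)<a_0\quad\Longrightarrow\quad|f'(\zeta)|^2\leq C_0\,\rho^{-2}A(f;S).
\end{equation}

\begin{lemma}\label{compact}
A sequence of discs of bounded area has a subsequence $f_k$ that converges to a disc $f$, locally uniformly outside a finite set $\Sigma\subset\D$, with
\[ A(f)+a_0\,\#\Sigma\leq\liminf A(f_k). \]
The set $\Sigma$ misses every open set on which the $|f_k'|$ are locally uniformly bounded.
\end{lemma}

\begin{proof}
Pass to a subsequence for which $|f_k'|^2d\lambda$ converges weakly on $\D$, and let $\Sigma$ be the set of atoms of mass at least $a_0$. By \eqref{small}, the $f_k$ are locally equicontinuous off $\Sigma$. A further subsequence converges there, and its limit extends across $\Sigma$. The limit measure dominates $|f'|^2d\lambda$ plus the atoms.
\end{proof}

We call any disc $f$ obtained in this way a \emph{limit} of the original sequence.

\subsection{Unitary frames}\label{frames}

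\begin{definition}
A disc $f$ is \emph{regular} if $A(f;\D\setminus\D_r)=O(1-r)$ as $r\to1$.
\end{definition}

Let $f$ be regular. By \eqref{small}, we have $|f'(\zeta)|=O((1-|\zeta|)^{-1/2})$, so $f$ extends to a H\"older continuous map on $\overline\D$. The graph of a continuous map $\overline\D\to X$ that is holomorphic on $\D$ has a basis of Stein neighbourhoods in $\C\times X$; this is due to Forstneri\v c, see \cite[Theorem 3.1]{Poletsky}. On a small such neighbourhood, the pull-back of $\mc T_X$ is topologically trivial, so it has a holomorphic frame $\xi_1,\dots,\xi_n$ by Grauert's theorem. We view the $\xi_i$ as vector fields tangent to the slices $\{\zeta\}\times X$ and compose their flows. This gives a holomorphic map $\Psi(\zeta,y,w)\in X$, defined for $(\zeta,y)$ near the graph and $w\in\C^n$ small, such that
\begin{equation}\label{spray}
\Psi(\zeta,y,0)=y,\qquad\partial_{w_i}\Psi(\zeta,y,0)=\xi_i(\zeta,y).
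\end{equation}

The $\gamma$-Gram matrix of the $\xi_i(\zeta,f(\zeta))$ is H\"older continuous and positive definite on $\partial\D$. By the classical factorisation theorem for such matrices \cite{CG}, there is a matrix function $M$, holomorphic on $\D$ and continuous and invertible on $\overline\D$, such that the frame
\[ e_j=\sum_iM_{ij}\,\xi_i(\zeta,f(\zeta)) \]
of $f^*\mc T_X$ is $\gamma$-orthonormal on $\partial\D$. Let $H$ be its $\gamma$-Gram matrix. Since $(\log\det H)_{\zeta\bar\zeta}=\theta(f',f')$, formula \eqref{jensen} gives
\begin{equation}\label{det}
\det H(0)=e^{-T(f)}.
\end{equation}

\begin{lemma}\label{gram}
Let $B_1,\dots,B_n$ be Blaschke products of degree at most two, and let $H_s$ be the $\gamma$-Gram matrix of the sections $s_j=B_je_j$. For $r$ close to $1$, we have
\[ \mean{\|H_s-I\|}{r}\leq C(1+A(f))\log(1/r), \]
where $C$ depends only on $\omega$ and $\gamma$. Moreover, $M'\in L^2(\D)$.
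\end{lemma}

\begin{proof}
Let $G\geq0$ be the Green potential on $\D$ with $G_{\zeta\bar\zeta}=-|f'|^2$. Then
\[ \mean{G}{r}=\frac2\pi\int k_{r,1}|f'|^2\dl\leq\frac2\pi A(f)\log(1/r). \]
For a constant unit vector $v\in\C^n$, the holomorphic section $\sigma=\sum v_js_j$ has $\gamma$-norm one on $\partial\D$. As the curvature of $\gamma$ is bounded, $(\log|\sigma|_\gamma^2)_{\zeta\bar\zeta}\geq-C|f'|^2$. The maximum principle gives $\log|\sigma|^2_\gamma\leq CG$. Hence the eigenvalues $\nu_i$ of $H_s$ satisfy $\log\nu_i\leq CG$. In the same way, $-\log\det H\leq CG$. Therefore,
\[ \sum_i|\log\nu_i|=2\sum_i\log^+\nu_i-\log\det H_s\leq(2n+1)CG-\sum_j\log|B_j|^2. \]
Near $\partial\D$, the $\nu_i$ are close to one, so $\|H_s-I\|\leq2\sum|\log\nu_i|$. The estimate now follows from
\begin{equation}\label{blaschke}
\mean{\log|B_j|^2}{r}\geq4\log r\qquad(0<r<1).
\end{equation}

For the last statement, let $\nabla$ be the Chern connection of $\gamma$. The $e_j$ are bounded, so $(\tr H)_{\zeta\bar\zeta}\geq\sum|\nabla_\zeta e_j|^2_\gamma-C'|f'|^2$, with $C'$ depending on $f$. Apply \eqref{jensen} to $\tr H$, let $\rho\to1$, and divide by $\log(1/r)$. The estimate with $B_j=1$ shows that $\int_{\D_r}|\nabla_\zeta e_j|^2\dl$ stays bounded as $r\to1$. Since the covariant derivatives of the $\xi_i(\zeta,f(\zeta))$ are $O(1+|f'|)$, we get $M'\in L^2$.
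\end{proof}

\subsection{The second variation}

Suppose that $B_j(0)=0$, and let $w_j$ be $B_j$ times the $j$-th column of $M$. For small $t\in\C$, set
\[ f_{j,t}(\zeta)=\Psi(\zeta,f(\zeta),tw_j(\zeta)). \]
These discs depend holomorphically on $t$, have the same centre as $f$, and tend to $f$ uniformly as $t\to0$. Their derivative in $t$ at $t=0$ is $s_j=B_je_j$. The densities $|f_{j,t}'|^2$ and $\theta(f_{j,t}',f_{j,t}')$, and each of their derivatives in $t$ and $\bar t$, are $O(1+|f'|^2+|w_j'|^2)$. By Lemma \ref{gram}, $A(f_{j,t})$ and $T(f_{j,t})$ are thus smooth in $t$, and can be differentiated under the integral sign.

\begin{proposition}\label{hessian}
There is a constant $C_\gamma$, depending only on $\omega$ and $\gamma$, with the following property. For every regular disc $f$, there are Blaschke products $B_j$ of degree at most two, vanishing at $0$, such that at $t=0$:
\begin{enumerate}
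\item[(a)] $\partial_tT(f_{j,t})=0$ for every $j$;
\item[(b)] $\sum_j\partial_t\partial_{\bar t}T(f_{j,t})=\mean{(\tr_\gamma\theta)\circ f}{1}$;
\item[(c)] $\sum_j\partial_t\partial_{\bar t}A(f_{j,t})\leq C_\gamma(1+A(f))$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $j$ when treating a single variation. Since $\theta$ is closed, at $t=0$ we have
\[ \partial_t\,\theta(f_t',f_t')=\partial_\zeta\,\theta(s,f'),\qquad
\partial_t\partial_{\bar t}\,\theta(f_t',f_t')=\partial_\zeta\partial_{\bar\zeta}\,\theta(s,s). \]
The second identity and \eqref{jensen} give (b), because $s_j(0)=0$ and the $s_j$ are $\gamma$-orthonormal on $\partial\D$.

For (a), take $B=\zeta b_a$, where $b_a(\zeta)=(a-\zeta)/(1-\bar a\zeta)$ and $a\in\overline\D$. Note that $b_a$ is the constant $a$ when $|a|=1$. Integrating the first identity by parts gives
\[ \partial_tT(f_t)=\frac1\pi\int_\D b_a\,\theta(e,f')\dl=:\ell(a). \]
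The function $\ell$ is continuous on $\overline\D$ by dominated convergence, and $\ell(a)=a\,\ell(1)$ on $\partial\D$. It therefore has a zero, which we take as our $a$.

We now prove (c). Pulling back $i\ddb\omega\leq0$ by the map $(\zeta,t)\mapsto f_t(\zeta)$, and writing $\dot f_t=\partial_tf_t$, we find
\[ \partial_t\partial_{\bar t}|f_t'|^2+\partial_\zeta\partial_{\bar\zeta}|\dot f_t|^2
-2\operatorname{Re}\partial_{\bar\zeta}\partial_t\,\omega(f_t',\dot f_t)\leq0. \]
Let $\tau(u,v,w)=\sum(\partial_j\omega_{kl}-\partial_k\omega_{jl})u_jv_k\bar w_l$ be the tensor defined by $\partial\omega$. Then $\partial_t\,\omega(f_t',\dot f_t)=\partial_\zeta|\dot f_t|^2+\tau(\dot f_t,f_t',\dot f_t)$. At $t=0$, the integrable function $L=\sum_j\partial_t\partial_{\bar t}|f_{j,t}'|^2$ thus satisfies
\[ L\leq\partial_\zeta\partial_{\bar\zeta}\sum_j|s_j|^2+2\operatorname{Re}\partial_{\bar\zeta}\sum_j\tau(s_j,f',s_j). \]
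Both sums are linear in the tensor $\sum s_j\otimes\bar s_j$, which differs from $\gamma^{-1}$ by a tensor of $\gamma$-norm $\|H_s-I\|$. We may therefore write
\[ \sum_j|s_j|^2=(\tr_\gamma\omega)\circ f+v,\qquad\sum_j\tau(s_j,f',s_j)=\vartheta(f')+q. \]
Here $\vartheta$ is a smooth $(1,0)$-form on $X$ depending only on $\omega$ and $\gamma$, while $|v|\leq C\|H_s-I\|$ and $|q|\leq C\|H_s-I\|\,|f'|$. Since $f$ is holomorphic, we obtain
\[ L\leq C|f'|^2+v_{\zeta\bar\zeta}+2\operatorname{Re}q_{\bar\zeta}. \]
Multiply by $k_{r,\rho}$, integrate, and let $\rho\to1$. As $v$ vanishes on $\partial\D$, this gives
\[ \int k_{r,1}L\dl\leq CA(f)\log\frac1r+\frac\pi2\mean{|v|}{r}+\frac1r\int_{\D\setminus\D_r}|q|\dl. \]
Now divide by $\log(1/r)$ and let $r\to1$. The left side tends to $\int L\dl$. The middle term on the right is controlled by Lemma \ref{gram}. The last term tends to zero, because $\int_{\D\setminus\D_r}|f'|\dl=O(1-r)$ by regularity and the Cauchy--Schwarz inequality, and $H_s\to I$ uniformly at $\partial\D$.
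\end{proof}

\begin{remark}
Part (c) is the only place where plurinegativity is used.
\end{remark}

\section{(Co)-Higgs bundles in the hyperbolic case}\label{hyperbolic}

Throughout this section, $\omega$ is plurinegative. Suppose that $X$ is hyperbolic at $x_0$. Choose coordinates $z$ mapping a small neighbourhood of $x_0$ onto the unit ball $\mathbb B\subset\C^n$, with $z(x_0)=0$. By hyperbolicity, $|f'(\zeta)|$ is uniformly bounded whenever $|\zeta|\leq1/2$ and $f(\zeta)$ lies in this neighbourhood. Setting $U=\{|z|<1/4\}$, we can thus fix $r_0\in(0,1/4)$ such that
\begin{equation}\label{core}
f(0)\in U\quad\Longrightarrow\quad f(\D_{2r_0})\subset\{|z|<1/2\}.
\end{equation}
We have no control over $f$ outside $\D_{2r_0}$. The key step is the following estimate, whose prototype for K\"ahler metrics on hyperbolic manifolds is in \cite{OAI}.

\begin{proposition}\label{volume}
There is a constant $c>0$ such that every Hermitian metric $\gamma$ on $X$ with $\tr_\gamma\theta_\gamma\leq1$ satisfies $\gamma^n\geq c\,\omega^n$ on $U$.
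\end{proposition}

We argue by contradiction. Until the end of the proof, we fix such a metric $\gamma$ and a point $x\in U$ at which, in the coordinates $z$,
\begin{equation}\label{absurd}
\det\gamma(x)<e^{-3}\big(nr_0^4/4\big)^n.
\end{equation}

\subsection{Admissible functionals}

Let $\mc H$ be the set of discs of finite area with $f(0)=x$. For $f,g\in\mc H$, put
\[ Q(f)=\mean{|z\circ f|^2}{r_0},\qquad\|g-f\|^2=\mean{|z\circ g-z\circ f|^2}{r_0}. \]
By the identity theorem, $\|g-f\|=0$ only if $g=f$. For a sequence in $\mc H$ of bounded area, the set $\Sigma$ of Lemma \ref{compact} misses $\D_{2r_0}$, by \eqref{core}. Any limit $f$ therefore lies in $\mc H$, and $\|f_k-f\|\to0$ along the corresponding subsequence.

Let $\chi(t)=\log(1+e^t)$, so that $\chi(t)\geq\max(t,0)$ and $0<\chi'<1$. For $\delta\geq0$, set
\[ \Phi_\delta(f)=Q(f)-\chi(T(f))-\delta A(f),\qquad m=\sup_{\mc H}\Phi_0. \]
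We have $\Phi_0\leq1$, and $m\geq-\log2$ because of the constant disc. Choose $\varepsilon\in(0,1)$ with $2C_\gamma\varepsilon\leq1$, and then fix $\delta\in(0,\varepsilon]$ with $\sup\Phi_\delta>m-\varepsilon$. Then
\begin{equation}\label{bounds}
\Phi_\delta(f)>m-\varepsilon\quad\Longrightarrow\quad\delta A(f)<\varepsilon\ \text{ and }\ T(f)<3.
\end{equation}

We next construct functions that detect bubbling. Let $f\in\mc H$, let $N=\{\rho_-\leq|\zeta|\leq\rho_+\}$ be an annulus in $\D$, and choose $\rho_-<\rho<\rho_+<\rho'<1$. Apply the construction \eqref{spray} to $f$ on $\overline\D_{\rho'}$, and invert it in $w$. After rescaling, we obtain an open set $W\subset\D_{\rho'}\times X$ and a biholomorphism
\[ W\to\D_{\rho'}\times\mathbb B,\qquad(\zeta,y)\mapsto(\zeta,u(\zeta,y)),\qquad u(\zeta,f(\zeta))=0. \]
We call these data a \emph{tube about $f$}. For $g\in\mc H$, set $u_g(\zeta)=u(\zeta,g(\zeta))$ wherever this makes sense. We say that $g$ is \emph{central} for the tube if $u_g$ is defined on $N$ and $|u_g|\leq1/2$ there. The \emph{moments} of the tube are the functions
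\[ h(g)=\frac1{2\pi i}\oint_{|\zeta|=\rho}\zeta^l\,(u_g)_j\,d\zeta,\qquad l\geq0,\quad1\leq j\leq n. \]
They are defined when $u_g$ is defined on $|\zeta|=\rho$, and they satisfy $|h|\leq1$.

\begin{lemma}\label{moments}
All moments of a central disc $g$ vanish if and only if $u_g$ is defined on all of $\overline\D_\rho$.
\end{lemma}

\begin{proof}
One direction is Cauchy's theorem. Conversely, if the moments vanish, the Laurent series of $u_g$ has no negative terms. Hence $u_g$ extends holomorphically to $\D_{\rho_+}$, with norm at most $1/2$. This extension defines a map $\D_{\rho_+}\to X$, which equals $g$ by the identity theorem.
\end{proof}

\begin{definition}
Consider a functional on $\mc H$ of the form
\[ \Phi(g)=\Phi_\delta(g)-\sum_a\eta_a\|g-f_a\|^2+\sum_b\varepsilon_b\log|h_b(g)|. \]
Here the sums are finite, $f_a\in\mc H$, the $h_b$ are moments of tubes, $\eta_a,\varepsilon_b>0$ and $\sum\eta_a<1/2$. We set $\Phi(g)=-\infty$ if some $h_b(g)$ is zero or undefined. The \emph{deficit} of $g$ is $d_\Phi(g)=\sup\Phi-\Phi(g)$. We say that $\Phi$ is \emph{admissible} if $\sup\Phi>m-\varepsilon$, and every disc of sufficiently small deficit is central for the tubes of all the $h_b$.
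\end{definition}

The functional $\Phi_\delta$ itself is admissible. If $\Phi$ is admissible, then $\Phi\leq\Phi_\delta$, so discs $g$ of sufficiently small deficit satisfy the bounds \eqref{bounds}. They also satisfy $\varepsilon_b\log|h_b(g)|\geq m-\varepsilon-1$, so the $|h_b(g)|$ are bounded away from zero.

\begin{lemma}\label{dilation}
Let $\Phi$ be admissible. There are $\kappa,C>0$ and $r_1<1$ such that
\[ \delta A(g;\D\setminus\D_r)\leq d_\Phi(g)+C(1-r) \]
whenever $d_\Phi(g)<\kappa$ and $r_1\leq r<1$.
\end{lemma}

\begin{proof}
We compare $g$ with $g_r(\zeta)=g(r\zeta)$. All estimates are uniform over discs of small deficit. The terms $Q(g)$ and $\|g-f_a\|^2$ change by $O(1-r)$, by \eqref{core} and Cauchy's estimates. So does $\chi(T(g))$, because the area is bounded and
\[ T(g)-T(g_r)=\frac2\pi\int k_{r,1}\,\theta(g',g')\dl. \]
Consider the tube of $h_b$. As $g$ is central, its graph over $N$ lies in a fixed compact subset of $W$, and Cauchy's estimates bound $|g'|$ near $|\zeta|=\rho$. For $r$ close to $1$, the moment $h_b(g_r)$ is therefore defined and equals $h_b(g)+O(1-r)$. Since $|h_b(g)|$ is bounded below, $\log|h_b|$ also changes by $O(1-r)$. Finally, $A(g)-A(g_r)=A(g;\D\setminus\D_r)$. Hence
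\[ \sup\Phi\geq\Phi(g_r)\geq\Phi(g)+\delta A(g;\D\setminus\D_r)-C(1-r).\qedhere \]
\end{proof}

\begin{lemma}\label{nomax}
No admissible functional attains its supremum.
\end{lemma}

\begin{proof}
Suppose that $\Phi$ attains its supremum at $f$. By Lemma \ref{dilation}, $f$ is regular. Let $f_{j,t}\in\mc H$ be the variations of Proposition \ref{hessian}. For small $t$, the functions $h_b(f_{j,t})$ are defined, holomorphic and non-zero, so $\log|h_b(f_{j,t})|$ is harmonic in $t$. Applying $\partial_t\partial_{\bar t}$ to $Q(f_{j,t})$ or to $\|f_{j,t}-f_a\|^2$ gives $\mean{|dz(s_j)|^2}{r_0}$ at $t=0$. The term involving $\chi''$ vanishes by Proposition \ref{hessian}(a). Parts (b) and (c), together with \eqref{bounds}, then give
\begin{align*}
0\geq\sum_j\partial_t\partial_{\bar t}\Phi(f_{j,t})\big|_{t=0}
&\geq\frac12\sum_j\mean{|dz(s_j)|^2}{r_0}-1-\delta C_\gamma(1+A(f))\\
&\geq\frac12\sum_j\mean{|dz(s_j)|^2}{r_0}-2.
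\end{align*}
On the other hand, $D=\det(dz(e_1),\dots,dz(e_n))$ is holomorphic and nowhere zero on $\D_{2r_0}$. By \eqref{det} and \eqref{bounds}, we have $|D(0)|^2\geq e^{-3}/\det\gamma(x)$. Hadamard's inequality, the inequality of arithmetic and geometric means, and \eqref{blaschke} yield
\[ \sum_j\mean{|dz(s_j)|^2}{r_0}\geq n\exp\Big(\frac1n\mean{\log|B_1\cdots B_nD|^2}{r_0}\Big)\geq nr_0^4\,|D(0)|^{2/n}. \]
By \eqref{absurd}, the right side is greater than $4$. This is a contradiction.
\end{proof}

\subsection{Removing the bubbles}

For an admissible functional $\Phi$, let $\alpha(\Phi)$ be the infimum of $A(f)$ over all limits $f$ of maximising sequences of $\Phi$. By \eqref{bounds}, we have $0\leq\alpha(\Phi)\leq\varepsilon/\delta$.

\begin{lemma}\label{step}
For every admissible $\Phi$, there is an admissible $\Phi''$ with $\alpha(\Phi'')\geq\alpha(\Phi)+a_0/2$.
\end{lemma}

\begin{proof}
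Let $f$ be a limit of a maximising sequence of $\Phi$. Set $\Phi'(g)=\Phi(g)-\eta\|g-f\|^2$, where $\eta>0$ and $\eta+\sum\eta_a<1/2$. Then $\sup\Phi'=\sup\Phi$, so
\begin{equation}\label{deficit}
d_{\Phi'}(g)=d_\Phi(g)+\eta\|g-f\|^2.
\end{equation}
Hence $\Phi'$ is admissible, and $f$ is the only limit of its maximising sequences.

By Lemma \ref{dilation}, there are $r<1$ and $\kappa_0>0$ such that $A(g;\D\setminus\D_r)<a_0$ whenever $d_{\Phi'}(g)<\kappa_0$. By \eqref{small}, these discs are locally equicontinuous on $r<|\zeta|<1$. Every maximising sequence of $\Phi'$ therefore converges to $f$ locally uniformly on this annulus. Choose a tube about $f$ whose annulus $N$ lies in $r<|\zeta|<1$. After decreasing $\kappa_0$, we may assume that $\sup\Phi'-\kappa_0>m-\varepsilon$, and that every $g$ with $d_{\Phi'}(g)<\kappa_0$ is central, both for the new tube and for the old ones. In what follows, ``moment'' refers to the new tube.

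\smallskip
\emph{Claim 1. There are discs of arbitrarily small $\Phi'$-deficit that have a non-zero moment.}

Otherwise, there is a maximising sequence $g_k$ all of whose moments vanish. By Lemma \ref{moments} and the maximum principle, $u_{g_k}\to0$ uniformly on $\overline\D_\rho$. Thus $g_k\to f$ locally uniformly on all of $\D$. The quadratic terms of $\Phi'$ and the $h_b(g_k)$ then converge to their values at $f$. Also $T(g_k)\to T(f)$, because the areas are bounded and $\log(1/|\zeta|)$ vanishes on $\partial\D$. Finally, $A(f)\leq\liminf A(g_k)$. It follows that $\Phi'(f)=\sup\Phi'$, contradicting Lemma \ref{nomax}.

\smallskip
\emph{Claim 2. There is $\kappa\in(0,\kappa_0]$ with the following property. If $g$ is a limit of a sequence of discs of $\Phi'$-deficit less than $\kappa$, and $g$ has a non-zero moment, then $A(g)\geq A(f)+a_0/2$.}

Note that such a sequence converges to $g$ uniformly on $N$ along a subsequence, so $g$ is central. If the claim fails, then by \eqref{deficit} there are central discs $g^l\in\mc H$, each with a non-zero moment, such that $\|g^l-f\|\to0$ and $A(g^l)<A(f)+a_0/2$. Apply Lemma \ref{compact} to the $g^l$. The limit is $f$, and the bound on the areas forces $\Sigma=\emptyset$. For large $l$ in the subsequence, $u_{g^l}$ is therefore defined on $\overline\D_\rho$. All moments of $g^l$ then vanish, which is a contradiction.

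\smallskip
By Claim 1, we can choose a disc $g_0$ and a moment $h$ with $d_{\Phi'}(g_0)<\kappa/4$ and $h(g_0)\neq0$. Choose $\varepsilon'>0$ with $\varepsilon'\log|h(g_0)|>-\kappa/4$, and set
\[ \Phi''=\Phi'+\varepsilon'\log|h|. \]
Then $\Phi''\leq\Phi'$ and $\sup\Phi''>\sup\Phi'-\kappa/2$. A disc of $\Phi''$-deficit less than $\kappa/2$ thus has $\Phi'$-deficit less than $\kappa$, so $\Phi''$ is admissible. Along a maximising sequence of $\Phi''$, the value $|h|$ is eventually bounded away from zero. Any limit $g$ of such a sequence therefore has $h(g)\neq0$. By Claim 2, $A(g)\geq A(f)+a_0/2\geq\alpha(\Phi)+a_0/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{volume}]
Starting from $\Phi_\delta$ and applying Lemma \ref{step} finitely many times, we reach an admissible $\Phi$ with $\alpha(\Phi)>\varepsilon/\delta$, which is impossible. Hence \eqref{absurd} fails for all $\gamma$ as in the statement and all $x\in U$.
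\end{proof}

\subsection{The canonical bundle}

We use Popovici's criterion \cite[Theorem 1.3]{Popovici}: a line bundle on a compact complex manifold is big if it has a singular metric whose curvature current $\Theta$ is positive and satisfies $\int_X\Theta_{ac}^n>0$. Here $\Theta_{ac}$ is the absolutely continuous part. We construct $\Theta$ by a variant of Lamari's duality argument \cite{Lamari}.

\begin{theorem}\label{main}
Let $X$ be a compact connected complex manifold admitting a plurinegative metric. If $X$ is hyperbolic at one point, then $K_X$ is big.
\end{theorem}

\begin{proof}
Let $\mc C$ be the Banach space of continuous real $(n-1,n-1)$-forms, and $\mc P\subset\mc C$ the open cone of positive definite forms. Each $\Gamma\in\mc P$ equals $\gamma^{n-1}$ for a unique continuous Hermitian metric $\gamma$. Set
\[ J(\Gamma)=\int_U\Big(\frac{\omega^n}{\gamma^n}\Big)^{1/n}\gamma^n=\min_\beta\int_U\beta\wedge\Gamma, \]
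where $\beta$ runs over the continuous Hermitian metrics with $\beta^n=\omega^n$. The two expressions agree by the inequality of arithmetic and geometric means. They show that $J$ is positive, continuous, concave and homogeneous of degree one. We first prove that
\begin{equation}\label{degree}
\int_X\theta_\omega\wedge\Gamma\geq c_1J(\Gamma),\qquad c_1=c^{1/n}/n,
\end{equation}
for all smooth $\Gamma\in\mc P$ with $\ddb\Gamma=0$.

Write $\Gamma=\gamma_0^{n-1}$, and set $\Delta=\tr_{\gamma_0}i\ddb$ and $V_0=\int\gamma_0^n$. Put
\[ d=\int_X(\tr_{\gamma_0}\theta_{\gamma_0})\,\gamma_0^n=n\int_X\theta_\omega\wedge\Gamma. \]
As $\gamma_0$ is Gauduchon, the image of $\Delta$ consists of the smooth functions of integral zero. So there is $v$ with $\tr_{\gamma_0}\theta_{\gamma_0}+n\Delta v=d/V_0$. Let $d'>\max(d,0)$. The equation
\[ n\Delta w+d'/V_0=e^{v+w} \]
has a smooth solution, since very negative constants are subsolutions and very positive constants are supersolutions. The metric $\gamma=e^{v+w}\gamma_0$ satisfies
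\[ \tr_\gamma\theta_\gamma=e^{-v-w}(d/V_0+n\Delta w)\leq1. \]
Proposition \ref{volume} gives $e^{n(v+w)}\gamma_0^n\geq c\,\omega^n$ on $U$. Hence $d'=\int_Xe^{v+w}\gamma_0^n\geq c^{1/n}J(\Gamma)$. Letting $d'$ decrease to $\max(d,0)$, we see that $d>0$ and that \eqref{degree} holds.

By \eqref{degree}, the open convex cone $\{(\Gamma,t):\Gamma\in\mc P,\ t<c_1J(\Gamma)\}$ in $\mc C\times\mathbb R$ does not meet the subspace of pairs $(\Gamma,\int\theta_\omega\wedge\Gamma)$ with $\Gamma$ smooth and $\ddb$-closed. The Hahn--Banach theorem provides a continuous functional $(\Gamma,t)\mapsto\Theta(\Gamma)-bt$ that is positive on the cone and zero on the subspace. Letting $t\to-\infty$ shows that $b\geq0$. Since Gauduchon metrics exist, $b\neq0$, and we normalise $b=1$. Then $\Theta\geq c_1J$ on $\mc P$, so $\Theta$ is a positive $(1,1)$-current. Moreover, $\Theta-\theta_\omega$ annihilates all smooth $\ddb$-closed forms, and is therefore $\ddb$-exact \cite{Lamari}. Thus $\Theta$ is the curvature of a singular metric on $K_X$.

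It remains to estimate $\Theta_{ac}$ on $U$. Let $\gamma$ be a Hermitian metric that is constant in the coordinates $z$, and let $\psi\geq0$ be continuous with compact support in $U$. Testing $\Theta\geq c_1J$ on $\psi\gamma^{n-1}+t\omega^{n-1}$ and letting $t\to0$, we find
\[ \Theta\wedge\gamma^{n-1}\geq c_1(\omega^n/\gamma^n)^{1/n}\gamma^n \]
as measures on $U$. The same inequality then holds almost everywhere for $\Theta_{ac}$. Using a countable dense set of metrics, we see that at almost every point it holds for all $\gamma$ at once. At such a point, take $\gamma=\Theta_{ac}+t\omega$ with $t>0$. Since $\gamma^n\geq\Theta_{ac}\wedge\gamma^{n-1}$, we get $\gamma^n\geq c_1^n\omega^n$. Letting $t\to0$ gives $\Theta_{ac}^n\geq c_1^n\omega^n$ almost everywhere on $U$. By Popovici's criterion, $K_X$ is big.
\end{proof}

The corollary stated in the introduction follows from Theorem \ref{main} and Corollary \ref{generaltype}. In terms of the Kobayashi pseudodistance $d_X$, we have:

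\begin{corollary}
Suppose that $X$ admits a plurinegative metric and is not of general type; for example, $X$ is not Moishezon, or carries a non-trivial stable co-Higgs sheaf. Then for every $x\in X$ and every small coordinate ball $B$ about $x$, there is $y\in\partial B$ with $d_X(x,y)=0$.
\end{corollary}

\begin{proof}
Otherwise, by continuity of $d_X$, all points near $x$ are at $d_X$-distance at least some $\epsilon>0$ from $\partial B$. Discs centred at these points then map a fixed smaller disc into $B$. By Cauchy's estimates, $X$ is hyperbolic at $x$, contradicting Theorem \ref{main}.
\end{proof}

\begin{remark}
The set of hyperbolic points is open, and a hyperbolic point lifts to one on any modification that is an isomorphism near it. Theorem \ref{main} therefore holds as soon as some modification of $X$ is plurinegative. In particular, it holds in Fujiki's class $\mc C$.
\end{remark}

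\section{Co-Higgs bundles in the surface case}\label{surfaces}

We use the Enriques--Kodaira classification \cite{BHPV}. A minimal surface of class VII with $b_2=0$ is a Hopf surface, or an Inoue surface of type $S_M$, $S^+$ or $S^-$ \cite{Tel94}. Inoue surfaces are quotients of $\mathbb H\times\C$, with coordinates $(w,z)$, and $\partial_z$ spans a line subbundle of their tangent bundle \cite{Inoue}.

\begin{theorem}
A compact complex surface $X$ carries a non-trivial stable co-Higgs bundle for some Gauduchon metric if and only if one of the following holds:
\begin{enumerate}
\item $\kappa(X)=-\infty$, and the minimal model of $X$ is not an Inoue surface of type $S^\pm$.
\item $X$ is a hyperelliptic surface, an Inoue surface of type $S^-$, or a properly elliptic surface with $c_2(X)=0$ and $H^0(X,\mc T_X)=0$.
\end{enumerate}
The Higgs field can be chosen nilpotent exactly in the first case.
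\end{theorem}

\begin{proof}
We first show that in case 1, $\mu_{\max}(\mc T_X)>0$ for some Gauduchon metric. Equivalently, there is a non-zero map $L\to\wedge^b\mc T_X$, with $b\in\{1,2\}$, from a line bundle whose dual is not pseudo-effective. This property is inherited by a blow-up $\pi$ with exceptional curve $C$, on replacing $L$ by $\pi^*L(-C)$. We may thus assume that $X$ is minimal.

If $X$ is rational or ruled, then $K_X$ is not pseudo-effective. The same holds for Hopf surfaces, which are finitely covered by surfaces with a non-zero effective anticanonical divisor. On a surface of type $S_M$, the metric $|\partial_z|^2=\operatorname{Im}w$ is invariant, and its curvature is semipositive and non-zero. So $\partial_z$ spans a subbundle of positive degree.

For class VII with $b_2>0$, we follow Teleman \cite{Tel06}. Let $\omega$ be a Gauduchon form. Buchdahl's criterion \cite{Buchdahl} states that a real $\ddb$-closed $(1,1)$-form $\varphi$ differs from a Gauduchon form by an $i\ddb$-exact form if $\int\varphi^2>0$, $\int\varphi\wedge\omega>0$, and $\int_C\varphi>0$ for all irreducible curves with $C^2<0$. Set $\varphi_t=\omega+t\theta_\omega$ and $q(t)=\int\varphi_t^2$. Since $K_X^2=-b_2<0$, the polynomial $q$ has a unique positive zero $t_0$, and $q'(t_0)<0$. By minimality, $K_X\cdot C\geq0$ for all the above curves. The set of $t\in[0,t_0)$ for which $\varphi_t$ is equivalent to a Gauduchon form is open. It is also closed, by the criterion applied with a nearby such form in place of $\omega$. For $t$ close to $t_0$, we thus obtain a Gauduchon metric with $\int\theta_\omega\wedge\varphi_t=q'(t)/2<0$. Hence $K_X$ is not pseudo-effective. Proposition \ref{pairs}(a) now settles case 1.

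Let us now assume that $X$ is not as in case 1, and show that $\mu_{\max}(\mc T_X)\leq0$ for every Gauduchon metric. If $X$ is K\"ahler, then $\kappa(X)\geq0$, so $K_X$ is pseudo-effective. So is the canonical bundle of every foliation by curves on $X$, since otherwise its leaves would be rational \cite{Brunella}. This proves the claim for such $X$. If $X$ is not K\"ahler, its minimal model has a finite Galois \'etale cover $Z$ that is either a principal elliptic bundle over a curve of genus at least one \cite{Wall}, or a surface of type $S^+$. In both cases, there is an exact sequence
\begin{equation}\label{filtration}
0\to\mc O_Z\to\mc T_Z\to L\to0,
\end{equation}
where $L$ has a metric of seminegative curvature, induced by the base curve or by $\mathbb H$. A finite \'etale cover of $X$ is a blow-up of $Z$, and its tangent bundle is a subsheaf of the pull-back of $\mc T_Z$. The claim follows.

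By Proposition \ref{pairs}(b), no non-zero stable Higgs field is nilpotent, and it remains to decide when a finite \'etale cover $Y$ has more vector fields than $X$. A non-zero vector field on $Y$ vanishes nowhere. In the K\"ahler case, this is because $Y$ is not uniruled \cite{Lieberman}. In the non-K\"ahler case, the field descends to the minimal model, and every vector field on a finite \'etale cover of $Z$ is a section of the trivial subbundle in \eqref{filtration}. Indeed, $L$ has negative degree unless $Z$ is a primary Kodaira surface, and Kodaira surfaces are not parallelisable.

We may therefore assume that $c_2(X)=0$, so that $X$ is minimal. It is then a torus, a hyperelliptic surface, a Kodaira surface, a surface of type $S^\pm$, or a properly elliptic surface. In the last case, it has a finite \'etale cover that is a principal elliptic bundle over a curve of genus at least two \cite{Wall}. The maximum of $h^0(Y,\mc T_Y)$ over all covers is $2$ for tori and hyperelliptic surfaces, and $1$ in the other cases.

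Tori attain this maximum, and hyperelliptic surfaces do not. Surfaces of type $S^+$ attain it, and those of type $S^-$ do not, because a deck transformation sends $\partial_z$ to $-\partial_z$. Kodaira surfaces attain it. Indeed, the deck group of $Z$ acts on the lattice of the fibre by a character, and preserves the non-zero Chern class of the principal bundle; this character is thus trivial, and the vertical vector field descends. Finally, a properly elliptic surface with $c_2=0$ fails to attain the maximum exactly when it has no non-zero vector field. This gives the list in case 2.
\end{proof}

\end{document}
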